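\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true,allcolors=blue]{hyperref}
\def\R{\mathbb R}
\def\al{\alpha}\def\ga{\gamma}\def\de{\delta}\def\ep{\varepsilon}
\def\ka{\kappa}\def\la{\lambda}\def\na{\nabla}\def\pa{\partial}\def\Ga{\Gamma}
\def\bt{\mathbf t}\def\bn{\mathbf n}\def\bF{\mathbf F}\def\bff{\mathbf f}\def\bR{\mathbf R}
\newcommand{\jp}[1]{\langle #1\rangle}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\dv}{div}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}

\begin{document}
\title[Liouville problems in a quarter space]{The range of exponents in the nonlinear Liouville problem in a quarter space}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the Liouville theorem of Cabr\'e--Tan and Xiang holds for every exponent when $n=2$, and that it fails immediately above the critical exponent when $n\ge4$. The same construction gives positive solutions of the Dirichlet problem for the Lane--Emden equation in a half-space of dimension $n\ge5$.
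\end{abstract}
\maketitle

{\small
\noindent{\bf Keywords:} Nonexistence; Supercritical exponent; Pohozaev identity; Bubbles

\noindent{\bf 2020 Mathematics Subject Classification:} 35B09; 35B33; 35B53; 35J61
\tableofcontents}

\section{Introduction and main results}

This paper is concerned with the problem
\begin{equation}\label{P}
\begin{cases}
\Delta u=0,\quad u>0&\text{in }\R^{n+1}_{++}=\{(x,y)\in\R^n\times\R:x_n>0,\ y>0\},\\
u=0&\text{on }\{x_n=0,\ y\ge0\},\\
\pa_\nu u=u^p&\text{on }\{x_n>0,\ y=0\},
\end{cases}
\end{equation}
where $p\ge1$ and $\nu$ is the outer normal. A classical solution is one in $C^2(\R^{n+1}_{++})\cap C^1(\overline{\R^{n+1}_{++}})$.

Problem \eqref{P} is the local form of $A_{1/2}v=v^p$ in $\R^n_+$, where $A_{1/2}$ is the square root of the Dirichlet Laplacian. Cabr\'e and Tan \cite{CT} met it as a blow-up limit and excluded bounded solutions for $n\ge2$ and $1<p\le(n+1)/(n-1)$. Xiang \cite{X} then removed the boundedness assumption. We know of no larger range in the literature.

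\begin{theorem}[\cite{X}]\label{thm:X}
Let $n=1$ and $1\le p<\infty$, or let $n\ge2$ and $1\le p\le(n+1)/(n-1)$. Then \eqref{P} has no classical solution.
\end{theorem}

The proof uses the Kelvin transform and moving planes to reduce the problem to $n=1$, where moving spheres apply. The reduction breaks down for supercritical $p$.

The same obstacle appears in the Lane--Emden problem
\begin{equation}\label{LE}
-\Delta v=v^p,\quad v>0\quad\text{in }\R^n_+,\qquad v=0\quad\text{on }\pa\R^n_+.
\end{equation}
Gidas and Spruck \cite{GS} proved nonexistence for $1<p\le(n+2)/(n-2)$. After the work of Dancer \cite{D} and Farina \cite{F}, nonexistence was obtained for all $p>1$ among solutions that are bounded \cite{CLZ}, monotone or bounded on strips \cite{DSS}, or stable outside a compact set \cite{DFP}. See \cite{CHZ,LS} for recent extensions. These results suggest that \eqref{P} and \eqref{LE} have no solution at all, for any $p>1$. For \eqref{P} we prove this when $n=2$ and disprove it when $n\ge4$.

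\begin{theorem}\label{thm:two}
Let $n=2$. Then \eqref{P} has no classical solution for any $1\le p<\infty$.
\end{theorem}

\begin{theorem}\label{thm:main}
Let $n\ge4$. There is $p_*>\frac{n+1}{n-1}$ such that \eqref{P} has a classical solution for every $p\in(\frac{n+1}{n-1},p_*)$.
\end{theorem}

Thus the exponent in Theorem \ref{thm:X} is optimal for $n\ge4$. Adding dummy variables, we also get solutions for $p$ slightly above $(m+1)/(m-1)$ whenever $4\le m\le n$. We do not decide the remaining supercritical exponents, nor the case $n=3$.

Theorem \ref{thm:two} is proved in Section \ref{sec:two}. We combine the translation identity of Esteban and Lions \cite{EL} with Souplet's idea \cite{S} of closing a Pohozaev identity on a well chosen sphere. Localized Pohozaev identities in kernel form, which we use throughout, also play a central role in \cite{O}.

Theorem \ref{thm:main} is proved in Section \ref{sec:main}. For slightly supercritical $p$, a chain of bubbles with spacing $L$ behaves like a string with tension roughly proportional to $1/L$. We arrange such strings in nested horizontal polygons. Each polygon is held at its corners by the attraction of the next one, whose spacing is much smaller. The wall $\{x_n=0\}$ repels the strings, but the tensions grow so fast that the total sag is finite. The balance between supercriticality and interaction goes back to del Pino, Felmer and Musso \cite{DFM}. We also borrow weighted norms for many bubbles from \cite{WY,LWX} and the use of Pohozaev identities as reduced equations from \cite{PWY}. Balanced networks of bumps were used for another equation in \cite{AMPW}. Section \ref{sec:pre} contains preliminaries, and Section \ref{sec:ext} treats \eqref{LE}.

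We write $\jp z=(1+|z|^2)^{1/2}$, $t_+=\max(t,0)$ and $B_s^+=B(0,s)\cap\R^n_+$. The reflection of $z$ in the boundary of the half-space under consideration is $z^*$.

\section{Some preliminaries}\label{sec:pre}

Let $\ga\in\{1,2\}$, $a=n-\ga>0$, $p>1$ and $\al=\ga/(p-1)$. Put $K(x)=|x|^{-a}$ and $G(x,z)=K(x-z)-K(x-z^*)$. We work with the equation
\begin{equation}\label{IE}
v(x)=\int_{\R^n_+}G(x,z)v^p(z)\,dz,\qquad x\in\R^n_+.
\end{equation}

\begin{lemma}\label{lem:IE}
Let $\ga=1$ and $n\ge2$. If $u$ is a classical solution of \eqref{P}, then a fixed multiple $v$ of $u(\cdot,0)$ solves \eqref{IE}, and
\begin{equation}\label{mass}
\mathcal M:=\int_{\R^n_+}z_n(1+|z|)^{-n-1}v^p(z)\,dz\le C(n,p).
\end{equation}
Conversely, a positive, locally bounded solution of \eqref{IE} with $v^p\in L^1$ is a multiple of the trace of a classical solution of \eqref{P}.
\end{lemma}

\begin{proof}
Let $Pg(x,y)=c_n\int_{\R^n}(|x-z|^2+y^2)^{(1-n)/2}g(z)\,dz$, where $g$ is extended oddly in $z_n$ and $c_n$ is such that $\pa_\nu Pg=g$. By Hopf's lemma, $f=u^p(\cdot,0)$ is positive in $\R^n_+$. For $g\in C_c^\infty(\R^n_+)$ with $0\le g\le f$, the maximum principle and Hopf's lemma give $Pg\le u$. Hence $Pf\le u$. The even extension of $u-Pf$ in $y$ is a nonnegative harmonic function in a half-space that vanishes on the boundary, so it equals $bx_n$ with $b\ge0$. We have
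\[
G(x,z)\ge c\,x_nz_n(1+|x|)^{-n-1}(1+|z|)^{-n-1}.
\]
If $b>0$, this and $f\ge(bz_n)^p$ make $Pf$ infinite. So $b=0$ and \eqref{IE} holds. The same inequality gives $\mathcal M<\infty$ and $v\ge c\mathcal Mx_n(1+|x|)^{-n-1}$. Therefore $\mathcal M\ge c\mathcal M^p$, which proves \eqref{mass}.

Conversely, the odd extensions of $v$ and $v^p$ are locally H\"older continuous. So the single layer potential $P(v^p)$ is $C^1$ up to $\{y=0\}$, and a multiple of it solves \eqref{P}.
\end{proof}

Let $q=(n+\ga)/(n-\ga)$, and let $U=A\jp z^{-a}$ be the bubble, with $A>0$ chosen so that $U=K*U^q$. Letting $|z|\to\infty$ shows that $\int U^q=A$. Put $Z_0=z\cdot\na U+\frac a2U$ and $Z_l=\pa_lU$ for $1\le l\le n$. We use the nondegeneracy of $U$, proved in \cite{DDS} for $\ga=1$ and in \cite{R} for $\ga=2$: \emph{the solutions of $\phi=K*(qU^{q-1}\phi)$ with $|\phi|\le C\jp z^{-a}$ are exactly the linear combinations of $Z_0,\dots,Z_n$.}

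Fix $\sigma=1/8$ and a radial cutoff $0\le\zeta\in C_c^\infty(B(0,1))$, $\zeta\not\equiv0$. Let $\mathcal X$ be the space of continuous functions on $\R^n$ with $\|\psi\|=\sup\jp z^{n+\sigma}|\psi|<\infty$. Splitting the convolution at $|z'|=|z|/2$ gives
\begin{equation}\label{conv}
K*|\psi|\le C\|\psi\|\jp z^{-a}.
\end{equation}

\begin{lemma}\label{lem:lin}
For $E\in\mathcal X$ there are unique $\psi\in\mathcal X$ and $c_0,\dots,c_n\in\R$ with
\[
\psi-qU^{q-1}K*\psi=E+\sum_lc_l\zeta Z_l,\qquad\int\psi Z_l=0\quad(0\le l\le n).
\]
The map $\mathcal T:E\mapsto\psi$ is bounded and commutes with $O(n)$.
\end{lemma}

\begin{proof}
By \eqref{conv}, $U^{q-1}K*\psi$ decays like $\jp z^{-n-\ga}$, so $\psi\mapsto qU^{q-1}K*\psi$ is compact on $\mathcal X$. The kernel of the operator on the left is spanned by the $U^{q-1}Z_l$, and its range is orthogonal to the $Z_l$. The matrices $(\int\zeta Z_lZ_m)$ and $(\int U^{q-1}Z_lZ_m)$ are diagonal and positive. The Fredholm alternative now gives the result.
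\end{proof}

\section{Proof of Theorem \ref{thm:two}}\label{sec:two}

By Theorem \ref{thm:X} we may assume that $p>3$. Let $n=2$ and $\ga=1$, let $v$ be as in Lemma \ref{lem:IE}, and put $f=v^p$,
\[
F(s)=\int_{B_s^+}v^{p+1},\qquad Q(s)=\iint_{B_s^+\times B_s^+}\frac{x_2+z_2}{|x-z^*|^3}f(x)f(z)\,dx\,dz.
\]
The key point is the following universal bound.

\begin{lemma}\label{lem:univ}
$F(1)+Q(1)\le C$, where $C$ depends only on $p$.
\end{lemma}

\begin{proof}[Proof of Theorem \ref{thm:two}]
If $u$ solves \eqref{P}, so does $R^\al u(R\,\cdot)$. Lemma \ref{lem:univ} applied to this solution gives $R^{2\al}Q(R)\le C$ for all $R>0$. This is impossible, since $Q$ is positive and increasing.
\end{proof}

\begin{proof}[Proof of Lemma \ref{lem:univ}]
Put $\mathcal E=F+Q$. Let $1\le s\le2$, $D=B_s^+$, $D'=\R^2_+\setminus D$ and $X(x)=x-e_2$. Since $X\cdot\nu\ge0$ on the curved part of $\pa D$ and $v=0$ on the flat part,
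\[
\int_DfX\cdot\na v\ge-\frac2{p+1}F(s).
\]
On the other hand,
\[
\big(X(x)\cdot\na_x+X(z)\cdot\na_z\big)G=-G-2(x_2+z_2)|x-z^*|^{-3}.
\]
Inserting \eqref{IE} and symmetrizing over $D\times D$, we find
\[
\int_DfX\cdot\na v=-\tfrac12F(s)-Q(s)+\iint_{D\times D'}\big(\tfrac12G+X(x)\cdot\na_xG\big)f(x)f(z).
\]
To justify this, replace $K$ by $(|x|^2+\eta)^{-1/2}$ and let $\eta\to0$. The left side converges after an integration by parts, and the right side by dominated convergence. As $p>3$, we obtain
\begin{equation}\label{poh2}
\mathcal E(s)\le C\iint_{D\times D'}(G+|\na_xG|)f(x)f(z).
\end{equation}
For $x\in D$ the kernel here is at most $C\min(|x-z|^{-2},z_2|x-z|^{-3})$.

Fix $1\le t_0<t\le2$, and put $\eta=t-t_0$ and $\Lambda=1+\mathcal E(t)$. The layer $B_t^+\cap\{h<x_2\le2h\}$ is covered by $C/h$ squares of side $h$, and on each square the kernel of $Q$ is at least $ch^{-2}$. By the Cauchy--Schwarz inequality, the integral of $f$ over the layer is at most $C(h\Lambda)^{1/2}$. We sum this over dyadic $h\le\Lambda^{-1/3}$ and use \eqref{mass} above that height. The result is
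\[
\int_{B_t^+}f\le C\Lambda^{1/3}.
\]
Now push the measure $(\Lambda^{-1/3}f+\Lambda^{-1}v^{p+1})\,dx$ on $B_t^+$ forward under $x\mapsto|x|$, and apply the weak type inequality for the maximal function on $\R$. We get $s\in(t_0,t_0+\eta/2)$ such that, for all $0<r\le\eta/2$, the sets $A_r=\{x\in\R^2_+:||x|-s|\le r\}$ satisfy
\[
\int_{A_r}f\le C\Lambda^{1/3}r/\eta,\qquad\int_{A_r}v^{p+1}\le C\Lambda r/\eta .
\]
By the second bound and H\"older's inequality, $\int_{A_r\cap B(x,r)}f\le C\Lambda\eta^{-1}r^{1+1/(p+1)}$. Taking the geometric mean with the first bound, with weights $1/4$ and $3/4$, gives
\[
\int_{A_r\cap B(x,r)}f\le C\Lambda^{1/2}\eta^{-1}r^{1+\beta},\qquad\beta=\frac1{4(p+1)}.
\]

We use \eqref{poh2} with this $s$. Pairs with $r/2<|x-z|\le r\le\eta/2$ lie in $A_r\times A_r$ and contribute at most $C\Lambda^{5/6}\eta^{-2}r^\beta$, which is summable over dyadic $r$. By \eqref{mass}, pairs with $|x-z|>\eta/2$ contribute at most $C\Lambda^{1/3}\eta^{-3}$. Hence
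\[
\mathcal E(t_0)\le C\eta^{-3}\Lambda^{5/6}\le\tfrac12\mathcal E(t)+C(t-t_0)^{-18}.
\]
Since $\mathcal E(2)<\infty$, iteration along $t_j=2-\vartheta^j$, with $\frac12<\vartheta^{18}<1$, gives $\mathcal E(1)\le C$.
\end{proof}

\section{Proof of Theorem \ref{thm:main}}\label{sec:main}

We treat both values of $\ga$ together.

\begin{proposition}\label{prop:main}
Let $\ga\in\{1,2\}$ and $a=n-\ga\ge3$. There is $p_*>q$ such that for every $p\in(q,p_*)$, equation \eqref{IE} has a positive solution $v\in C(\overline{\R^n_+})$ with $v^p\in L^1$. This solution is unbounded on some strip $\{0<x_n<C\}$.
\end{proposition}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Apply Proposition \ref{prop:main} with $\ga=1$, and then Lemma \ref{lem:IE}.
\end{proof}

The rest of this section proves Proposition \ref{prop:main}. Put $\ka=a-2\al$, so that $p\downarrow q$ as $\ka\downarrow0$. We choose, in this order, a large integer $M$, a large integer $\Theta$, a small $\ka>0$ and a large integer $J$. Set $\theta=\pi/M$ and $\de=\theta/4$. We build the polygons $\Ga_0,\dots,\Ga_N$ with estimates independent of $N$, and let $N\to\infty$ at the end.

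Constants in $O(\cdot)$ depend only on $n$. The constants $C_\theta,c_\theta$ may also depend on $\theta$. The constants $C,c$, and those in $O_\Theta(\cdot)$, may depend on $n,\theta,\Theta$. By $o(1)$ we mean a quantity that is uniformly as small as we please when $\ka$ is small and $J\ge J(\ka)$.

\subsection{Configurations}

Let
\[
S=\sum_{t\ge1}t^{-a},\qquad I=\int_\R\jp t^{-a-2}dt,\qquad b_0=\frac\ga{2n}\int U^{q+1},
\]
and define $\ep$ and $d_*$ by
\[
aA^2S\ep^a=b_0\ka,\qquad d_*^a=\frac{I\,\Theta^{1-a/2}}{2\theta S}.
\]
Then $\ep=o(1)$. Also $d_*\to0$ and $\Theta d_*\to\infty$ as $\Theta\to\infty$.

Let $\bn_k=e_1$ for even $k$ and $\bn_k=\cos\theta\,e_1+\sin\theta\,e_2$ for odd $k$. Let $\bt_k$ be the unit vector of the $(x_1,x_2)$-plane with $\bt_k\perp\bn_k$ and $\bt_k\cdot\bn_{k+1}>0$. Put $P_k=\operatorname{span}(\bn_k,e_n)$ and $J_k=J\Theta^k$. Let $\mathfrak G$ be the group generated by the reflections in $\bt_0^\perp$, in $\bt_1^\perp$, and in $e_l^\perp$ for $3\le l\le n-1$.

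A \emph{configuration} is a choice of the parameters
\begin{gather*}
\la_{k,j}\in[-\de,\de]\quad(0\le j\le J_k),\\
\beta_{k,j}\in[-\de,\de],\quad s_{k,j}\in P_k,\ |s_{k,j}|\le\de\quad(0\le j<J_k)
\end{gather*}
for $0\le k\le N$, and of $\omega_k\in P_{k+1}$ with $|\omega_k-\bn_{k+1}|\le\frac12$ for $0\le k<N$. The configurations form a compact convex set. Starting from $\xi_{0,0}=e_1$, define
\begin{gather*}
\xi_{k,j+1}=\xi_{k,j}+L_k\big((1+\beta_{k,j})\bt_k+s_{k,j}\big),\\
\xi_{k+1,0}=\xi_{k,J_k}+d_*L_k\frac{\omega_k}{|\omega_k|^{1+1/a}},
\end{gather*}
where $L_k>0$ is determined by the condition $\xi_{k,J_k}\in P_{k+1}$.

The $\mathfrak G$-images of $\xi_{k,0},\dots,\xi_{k,J_k}$ are called \emph{centers}. Joined in order, they form a closed polygonal line $\Ga_k$, along which we extend the index $j$ periodically. The images of $\xi_{k,0}$ are the \emph{midpoints} of $\Ga_k$, and those of $\xi_{k,J_k}$ are its \emph{corners}. So $\Ga_k$ is close to a regular $M$-gon, and its corners almost touch the midpoints of $\Ga_{k+1}$. Put $r_k=\xi_{k,0}\cdot\bn_k$.

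\begin{lemma}\label{lem:geo}
\begin{enumerate}
\item[(i)] $J_kL_k=\theta r_k(1+O(\theta))$ and $1+\theta^2/5\le r_{k+1}/r_k\le1+\theta^2$. Hence $L_{k+1}/L_k=\Theta^{-1}(1+O(\theta))$.
\item[(ii)] Two centers that are $t$ steps apart along $\Ga_k$ are at a distance between $c_\theta tL_k$ and $2tL_k$.
\item[(iii)] If $x\in\Ga_k$ and $x'\in\Ga_{k+1}$, then
\[
|x-x'|\ge c_\theta\big(d_*L_k+\dist(x,\text{corners of }\Ga_k)\big).
\]
\item[(iv)] $\dist(\Ga_k,\Ga_l)\ge c_\theta r_l$ for $l\ge k+2$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $\bar\beta$ and $\bar s$ be the means of $\beta_{k,j}$ and $s_{k,j}\cdot\bn_k$. The condition on $L_k$ reads $J_kL_k(1+\bar\beta)=(r_k+J_kL_k\bar s)\tan\theta$. Therefore
\[
R_k:=\xi_{k,J_k}\cdot\bn_{k+1}=r_k\big(1+\theta^2/2+\theta\bar s+O(\theta^3)\big),
\]
while $d_*L_k/4\le r_{k+1}-R_k\le2d_*L_k$. This gives (i). Each step changes the polar angle in the $(x_1,x_2)$-plane by $(1+O(\theta))L_k/r_k$, always in the same direction. This gives (ii).

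Folding two points into the wedge between $P_0$ and $P_1$ does not increase their distance. In this wedge put $y_1=x\cdot\bt_{k+1}\ge0$ and $y_2=x\cdot\bn_{k+1}$. Since $\bt_k=\sin\theta\,\bn_{k+1}-\cos\theta\,\bt_{k+1}$, we have
\[
y_2\le R_k-\tfrac23\theta y_1\ \text{ on }\Ga_k,\qquad y_2\ge r_{k+1}-\tfrac13\theta y_1\ \text{ on }\Ga_{k+1}.
\]
On $\Ga_k$ the distance to the corner is $O(y_1)$. Comparing the values of $y_2+\theta y_1/3$ on the two polygons gives (iii). As $y_1\le\theta R_k(1+O(\theta))$ on $\Ga_k$, the same inequalities show that $|(x_1,x_2)|\le R_k$ on $\Ga_k$ and $|(x_1,x_2)|\ge(1-\theta^2/9)r_{k+1}$ on $\Ga_{k+1}$. Together with (i), this gives (iv).
\end{proof}

The center $\xi_{k,j}$ and its images receive the scale $\mu=\ep L_ke^{2\la_{k,j}/a}$ and the mass $m=\mu^{(a+\ka)/2}=\mu^{n-\al p}$. We often label all centers by one index $i$, and write $d_{ij}=|\xi_i-\xi_j|$. The typical mass, the density and the \emph{tension} of $\Ga_k$ are
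\[
\bar m_k=(\ep L_k)^{(a+\ka)/2},\qquad\rho_k=\bar m_k/L_k,\qquad T_k=aA^2S\,\bar m_k^2L_k^{-a-1}.
\]
Thus $T_kL_k=b_0\ka(\ep L_k)^\ka$. Since $r_k\le2^k$ and $L_k\le J^{-1}(2/\Theta)^k$, we have $\rho_k\le L_k^{1/2}$ and
\begin{equation}\label{sums}
\sum_im_i\le\sum_i\mu_i^{5/4}\le CJ^{-1/4},\qquad\sum_k\Big(L_k+\frac{r_k}{T_k}\Big)=o(1).
\end{equation}
We use the following consequence of Lemma \ref{lem:geo} repeatedly.
\begin{enumerate}
\item[(P)] The centers of $\Ga_{k-1}\cup\Ga_k\cup\Ga_{k+1}$ are $cL_k$-separated, and they satisfy $\mu_i\le C\ep L_k$ and $m_i\le C\bar m_k$. At most $CR/L_k$ of them lie in a ball of radius $R\ge L_k$. All other centers are at distance at least $c$ from $\Ga_k$.
\end{enumerate}

\subsection{Reduction to finitely many equations}

Put the wall at height $H=\min_i\xi_i\cdot e_n-1$, and let $\Pi=\{x_n>H\}$. Define $\mathcal Gf(x)=\int_\Pi(K(x-z)-K(x-z^*))f(z)\,dz$ for $x\in\Pi$, and $\mathcal Gf=0$ elsewhere. With $z_i=(x-\xi_i)/\mu_i$ and $\psi_i\in\mathcal X$, set
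\[
f_i=\mu_i^{-\al p}(U^q+\psi_i)(z_i),\qquad f=\sum_if_i,\qquad v=\mathcal Gf.
\]

\begin{lemma}\label{lem:red}
For every configuration there are $\psi_i$ with $\|\psi_i\|=o(1)$, and constants $c_{il}$, such that
\[
f=v_+^p+\sum_ih_i,\qquad h_i=\mu_i^{-\al p}\sum_{l=0}^nc_{il}(\zeta Z_l)(z_i).
\]
They depend continuously on the configuration, and $f$ is $\mathfrak G$-invariant. Moreover $\mu_i^\al v=U(z_i)+o(1)$ for $|z_i|\le1$.
\end{lemma}

\begin{proof}
Put
\[
W=\sum_i\mu_i^{-\al}\jp{z_i}^{-a},\qquad g_i=\mu_i^{-\al p}\jp{z_i}^{-n-1/6},\qquad\chi_i=g_i\Big/\sum_jg_j .
\]
If $\xi_j$ is the center nearest to $x$, then $|x-\xi_i|\ge d_{ij}/2$. So (P) and \eqref{sums} give $\sum_i\jp{z_i}^{-5/4}\le C$. Since $a\ge3$ and $p-1\ge2\ga/a$, we have $ap-\frac54(p-1)\ge n+\frac16$. H\"older's inequality therefore gives
\[
W^p\le\Big(\sum_i\jp{z_i}^{-5/4}\Big)^{p-1}\sum_i\mu_i^{-\al p}\jp{z_i}^{-ap+\frac54(p-1)}\le C\sum_ig_i .
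\]
That is, $\chi_iW^p\le Cg_i$.

Let $\max_i\|\psi_i\|\le\eta\le1$. Then $|v|\le CW$ by \eqref{conv}. Let $\xi_i\in\Ga_k$, and let $z_i$ range over a fixed ball. By (P) and \eqref{sums}, $\sum_{j\ne i}g_j\le C(\bar m_kL_k^{-n}+1)$ there, and the other centers and the wall contribute at most $C(\bar m_kL_k^{-a}+1)$ to $v$. Hence, on that ball,
\[
\chi_i=1+o(1),\qquad\mu_i^\al v=U+K*\psi_i+o(1).
\]
Define
\[
E_i(\psi)(z)=\mu_i^{\al p}(\chi_iv_+^p)(\xi_i+\mu_iz)-U^q-qU^{q-1}K*\psi_i .
\]
Both $E_i(\psi)$ and its derivative in a unit direction $\psi'$ are bounded by $C\jp z^{-n-1/6}$, which decays faster than $\jp z^{-n-\sigma}$. On a fixed ball, $E_i(0)=o(1)$, and the derivative is bounded by $C\eta U^q+o(1)$, because $|K*\psi_i|\le C\eta U$. Thus $\|E_i(0)\|=o(1)$, and $E_i$ has Lipschitz constant $C\eta+o(1)$.

For small fixed $\eta$, the map $\psi\mapsto(\mathcal TE_i(\psi))_i$ is therefore a contraction, and its fixed point is $o(1)$. At the fixed point $f_i=\chi_iv_+^p+h_i$, and we sum over $i$. For fixed $\psi$, each $E_i$ is continuous in the configuration, locally uniformly in $z$ and hence in $\mathcal X$. So continuity and invariance follow from uniqueness.
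\end{proof}

Define the \emph{force} and the \emph{dilation term} at $\xi_i$ by
\[
\bF_i=\int h_i\na v,\qquad D_i=\int h_i\Big((x-\xi_i)\cdot\na v+\frac{nv}{p+1}\Big).
\]
Moving the derivatives onto $h_i$, we see that $(D_i,\mu_i\bF_i)$ is obtained from $(c_{il})_l$ by the matrix $\mu_i^\ka(\operatorname{diag}(\int\zeta Z_l^2)+o(1))$. Hence
\begin{equation}\label{detect}
h_i=0\quad\text{if and only if}\quad D_i=0\text{ and }\bF_i=0 .
\end{equation}

\subsection{Computation of the forces}

Since $f$ is bounded, $v$ is H\"older continuous, and so is $f$. It follows that $v,f\in C^1(\Pi)$. Let $X$ be a Lipschitz vector field with compact support in $\{x_n\ge H+\frac12\}$. The integral of $v_+^p(X\cdot\na v+v\dv X/(p+1))$ vanishes. Symmetrizing as in Section \ref{sec:two}, we obtain
\begin{equation}\label{poh}
\sum_i\int h_i\Big(X\cdot\na v+\frac{v\dv X}{p+1}\Big)=\iint I_X(x,z)f(x)f(z)\,dx\,dz+\mathcal R(X),
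\end{equation}
where
\[
I_X(x,z)=K(x-z)\Big[\frac{\dv X(x)}{p+1}-\frac a2\,\frac{(X(x)-X(z))\cdot(x-z)}{|x-z|^2}\Big].
\]
The term $\mathcal R(X)$ comes from $\int_\Pi K(x-z^*)f(z)\,dz$. This function and its gradient are bounded by $C\|f\|_{L^1}\le C$ on the support of $X$, so
\[
|\mathcal R(X)|\le C\int|f|(|X|+|\dv X|).
\]

Let $B_i=B(\xi_i,\mu_i/\sqrt\ep)$. Lemma \ref{lem:red} and \eqref{conv} give
\begin{equation}\label{fi}
\begin{gathered}
\int_{B_i}f_i=m_i(A+o(1)),\qquad\int_{\R^n\setminus B_i}|f_i|=o(1)m_i,\qquad\int|f_i|\le Cm_i,\\
|f_i(x)|\le Cm_i\mu_i^\sigma|x-\xi_i|^{-n-\sigma},\qquad K*|f_i|(x)\le Cm_i|x-\xi_i|^{-a}.
\end{gathered}
\end{equation}

\begin{lemma}\label{lem:dil}
For $\xi_i\in\Ga_k$,
\[
\frac{D_i}{T_kL_k}=-1+\frac1{2S}\sum_{j\ne i}\frac{m_im_j}{\bar m_k^2}\Big(\frac{L_k}{d_{ij}}\Big)^a+o(1).
\]
\end{lemma}

\begin{proof}
Let $B=B(\xi_i,cL_k)$, with $c$ so small that $4B$ contains no other center. In \eqref{poh} take $X$ equal to $x-\xi_i$ in $B$ and supported in $2B$, with $|\na X|\le C$. The left side is $D_i$. Also $|I_X|\le CK$ and $|\mathcal R(X)|\le C\bar m_k=o(1)T_kL_k$. Note that $\bar m_k^2L_k^{-a}$ is a fixed multiple of $T_kL_k$.

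On $B\times B$ we have
\[
I_X=\Big(\frac n{p+1}-\frac a2\Big)K=-\frac{\ga\ka}{2(n-\ka)}K .
\]
Since $|f-f_i|\le C\bar m_kL_k^{-n}$ in $B$, we have $\iint_{B\times B}Kff=\mu_i^\ka(\int U^{q+1}+o(1))$. So $B\times B$ contributes $-T_kL_k(1+o(1))$.

On $2B\setminus B$ the mass of $|f|$ is $o(1)\bar m_k$, and $K*|f|\le C\bar m_kL_k^{-a}$. So pairs with a point in $2B\setminus B$ contribute $o(1)T_kL_k$.

Finally let $x\in B$ and $z\notin2B$, and put $\epsilon(x)=|x-\xi_i|/L_k$. Then
\[
I_X(x,z)+I_X(z,x)=K(x-z)\Big(\frac n{p+1}+O_\Theta(\epsilon(x))\Big),
\]
and by \eqref{fi} and (P),
\[
\int_{\R^n\setminus2B}K(x-z)f(z)\,dz=A\sum_{j\ne i}m_jd_{ij}^{-a}+\big(o(1)+O_\Theta(\epsilon(x))\big)\bar m_kL_k^{-a}.
\]
The corresponding integral of $|f|$ is at most $C\bar m_kL_k^{-a}$. Moreover $\int_Bf=m_i(A+o(1))$ and $\int_B\epsilon|f|=o(1)m_i$. So these pairs contribute $\frac a2A^2\sum_{j\ne i}m_im_jd_{ij}^{-a}+o(1)T_kL_k$. All other pairs have $I_X=0$.
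\end{proof}

We compare the forces $\bF_i$ with those between point masses,
\[
\bff_{ij}=aA^2m_im_j\frac{\xi_j-\xi_i}{d_{ij}^{a+2}},\qquad\bF_i^0=\sum_{j\ne i}\bff_{ij}.
\]
The errors must not accumulate along a polygon, so we compare their work along piecewise rigid motions. A \emph{Killing field} is an affine vector field with antisymmetric gradient.

\begin{lemma}\label{lem:work}
Fix $k$ and $0\le\tau\le Cr_k$. Let $\Sigma$ be a set of at most $4M$ centers of $\Ga_k$ that contains its midpoints and corners. Attach a Killing field $Y_i$ to every center, and assume the following.
\begin{enumerate}
\item[(a)] $Y_i$ is the same for all centers of $\bigcup_{l<k}\Ga_l$, and it is the same for all centers of $\bigcup_{l>k}\Ga_l$. Along $\Ga_k$ it changes only across steps with an endpoint in $\Sigma$.
\item[(b)] $|\na Y_i|\le C$, $|Y_i(\xi_i)|\le Cr_k$, and $|Y_i(\xi_i)-Y_j(\xi_j)|\le C(\tau+d_{ij})$.
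\end{enumerate}
Then
\begin{equation}\label{pairs}
\sum_{Y_i\ne Y_j}|\bff_{ij}|\le C(T_k+1),\qquad\sum_{Y_i\ne Y_j}|\bff_{ij}|\,d_{ij}\le C(T_kL_k+1),
\end{equation}
and
\begin{equation}\label{work}
\Big|\sum_i\int h_i\,Y_i\cdot\na v-\sum_i\bF_i^0\cdot Y_i(\xi_i)\Big|\le o(1)T_k(\tau+L_k)+Cr_k .
\end{equation}
\end{lemma}

\begin{proof}
Put $\ell(x)=\min(1,L_k+\dist(x,\Sigma))$. By (a) and Lemma \ref{lem:geo},
\begin{equation}\label{sep}
Y_i\ne Y_j\quad\Longrightarrow\quad d_{ij}\ge c\,\ell(\xi_i).
\end{equation}
So if $Y_i\ne Y_j$ and $R\le d_{ij}<2R$ with $R$ small, then $R\ge cL_k$ and both centers lie within $CR$ of $\Sigma$. By (P), such pairs have $\sum m_im_j\le C\rho_k^2R^2$. Summing over dyadic $R$, and using $a\ge3$, $\rho_k^2L_k^{1-a}\le CT_k$ and \eqref{sums}, gives \eqref{pairs}.

\emph{Step 1: the vector field.} Let $d(x)$ be the distance from $x$ to the set of centers. Let $\phi_i(x)$ be the average of the indicator function of the Voronoi cell of $\xi_i$ against a mollifier supported in $B(x,d(x)/4)$. Then $\sum\phi_i=1$ and $\sum|\na\phi_i|\le C/d$, and $\phi_i(x)\ne0$ implies $|x-\xi_i|\le\frac32d(x)$. Put
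\[
X=\chi(d)\sum_i\phi_iY_i,
\]
where $\chi$ is smooth, equal to $1$ on $[0,\frac14]$ and equal to $0$ on $[\frac12,\infty)$. By \eqref{sep} there is $c_1>0$ such that
\begin{equation}\label{rigid}
d(x)\le c_1\ell(x)\quad\Longrightarrow\quad X\text{ equals a single }Y_i\text{ on }B(x,c_1\ell(x)).
\end{equation}
In particular $X=Y_i$ on $B_i$, so the left side of \eqref{poh} is the first sum in \eqref{work}.

By (b) we have $|X|\le Cr_k$. Where $d\le\frac14$, we also have $|\na X|\le C(1+\tau/d)$ and $|X(x)-X(z)|\le C(\tau+|x-z|+d(x)+d(z))$. Note that $d\le\ell$ where $\ell<1$. Using \eqref{rigid}, and separating the cases $|x-z|\le\ell(x)/2$ and $|x-z|>\ell(x)/2$, we get
\begin{equation}\label{lip}
|\na X(x)|+\frac{|X(x)-X(z)|}{|x-z|}\le C\Big(1+\frac\tau{\ell(x)}\Big)+Cr_k\mathbf 1_{\{\ell(x)+|x-z|\ge1/8\}}.
\end{equation}

\emph{Step 2: the cores.} Write $f=f^c+f^t$, where $f^c=\sum f_i\mathbf 1_{B_i}$. For $x\in B_i$ and $z\in B_j$,
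\[
I_X(x,z)=-\frac a2\,\frac{(Y_i-Y_j)(x)\cdot(x-z)}{|x-z|^{a+2}}.
\]
This vanishes if $Y_i=Y_j$. Otherwise it differs from $I_X(\xi_i,\xi_j)$ by at most $C\sqrt\ep(\tau+d_{ij})d_{ij}^{-a-1}$. By \eqref{fi} and \eqref{pairs}, $\iint I_Xf^cf^c$ equals $\sum_i\bF_i^0\cdot Y_i(\xi_i)$ up to an error allowed in \eqref{work}.

\emph{Step 3: the tails.} The first term of $I_X$ vanishes when $x$ lies in some $B_i$, and the second term is symmetric in $x$ and $z$. So in the rest of the double integral we may assume that the factor at $x$ is $f^t(x)$. By \eqref{rigid}, both terms vanish unless $d(x)>c_1\ell(x)$ or $|x-z|\ge c_1\ell(x)$. By \eqref{fi} and (P), the integral of $K(x-z)\sum_j|f_j(z)|$ over the remaining $z$ is at most
\[
C\sum_jm_j\big(\ell(x)+|x-\xi_j|\big)^{-a}\le C\big(\rho_k\ell(x)^{1-a}+1\big).
\]
By \eqref{lip}, the rest of the right side of \eqref{poh}, including $\mathcal R(X)$, is thus bounded by
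\[
Cr_k+C\int|f^t|\Big(1+\frac\tau\ell\Big)(\rho_k\ell^{1-a}+1).
\]
The region $\{\ell\ge c\}$ contributes at most $Cr_k$. For $L_k\le R\le c$, \eqref{fi} and (P) give
\[
\int_{\{\ell\le2R\}}|f^t|\le o(1)\rho_kR+CR^n ,
\]
where the last term accounts for the polygons other than $\Ga_{k-1},\Ga_k,\Ga_{k+1}$. So the rest of the integral is at most
\[
C\sum_{\substack{R\text{ dyadic}\\L_k\le R\le c}}(R+\tau)\big(o(1)\rho_k+R^{n-1}\big)\big(\rho_kR^{1-a}+1\big)\le o(1)T_k(\tau+L_k)+Cr_k .
\]
Here we used $a\ge3$ and $\rho_k|\log L_k|\le C$.
\end{proof}

\subsection{Solving the reduced equations}

\begin{lemma}\label{lem:solve}
There is a configuration for which $h_i=0$ at every center, except possibly at the corners of $\Ga_N$.
\end{lemma}

\begin{proof}
\emph{Step 1: interaction between different polygons.} Let $\xi_i\in\Ga_k$ be $t$ steps away from the nearest corner. By Lemma \ref{lem:geo} and the choice of $d_*$, for $b\in\{a,a+1\}$,
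\[
\sum_{\xi_j\in\Ga_{k+1}}m_jd_{ij}^{-b}\le C_\theta\bar m_kL_k^{-b}\,d_*^a(d_*+t)^{1-b}.
\]
Hence the sum of $|\bff_{ij}|$ over $\Ga_k\times\Ga_{k+1}$ is at most $C_\theta T_k\le C_\theta T_{k+1}/\Theta$. It is at most $C_\theta d_*^aT_k$ if the corners of $\Ga_k$ are left out. Likewise,
\begin{align*}
\sum_{\xi_j\in\Ga_{k+1}}m_im_jd_{ij}^{-a}&\le C_\theta d_*T_kL_k&&(\xi_i\in\Ga_k),\\
\sum_{\xi_i\in\Ga_k}m_im_jd_{ij}^{-a}&\le C_\theta\Theta^{-a/2}d_*^{-a}T_kL_k\le\frac{C_\theta}\Theta T_{k+1}L_{k+1}&&(\xi_j\in\Ga_{k+1}).
\end{align*}
Pairs at distance at least $c$ are negligible by \eqref{sums}. So we can fix $\Theta$ so large that $\Theta d_*\ge1/\theta$ and
\begin{equation}\label{cross}
\sideset{}{'}\sum_{\xi_i\in\Ga_k,\ \xi_j\notin\Ga_k}|\bff_{ij}|\le\theta^2T_k,\qquad\sum_{\xi_j\notin\Ga_k}m_im_jd_{ij}^{-a}\le\theta^2T_kL_k\quad(\xi_i\in\Ga_k).
\end{equation}
The prime means that pairs formed by a corner of $\Ga_k$ and a center of $\Ga_{k+1}$ are left out. From now on, terms $o(1)$ are absorbed in $O(\theta^2)$.

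\emph{Step 2: the equations in flux form.} Fix $k$, and label the centers of $\Ga_k$ by $j\in\mathbb Z$. We drop the index $k$ from $T,L,\bt,\bn$ and from the parameters. By symmetry, all forces lie in $\operatorname{span}(\bt,P_k)$, and $\bF_0\in P_k$, $\bF_{J_k}\in P_{k+1}$. Let $\perp$ denote the $P_k$-component. Put
\begin{gather*}
\Phi_j=\frac1T\sum_{\substack{i\le j<l\\l-i\le J_k}}\bff_{il},\\
\bR_j=\frac1T\Big(\tfrac12\bF_0+\sum_{i=1}^j\bF_i\Big)+(\Phi_0\cdot\bt-1)\bt\qquad(0\le j<J_k).
\end{gather*}
If all $\bR_j$ vanish, then $\bF_j=0$ for $0\le j<J_k$.

Apply Lemma \ref{lem:work} with $\tau=1$, taking $Y_i$ to be a unit translation on the arc $\{1,\dots,j\}$, or at the single center $0$ or $J_k$, and $Y_i=0$ elsewhere. It shows that we may replace $\bF_i$ by $\bF_i^0$ in $\bR_j$ and in $\bF_{J_k}/T$, with error $o(1)$. The centers of $\Ga_k$ within $J_k$ steps of $\xi_j$ exert the force $T(\Phi_j-\Phi_{j-1})$ on it. By symmetry, $\frac12(\Phi_0+\Phi_{-1})=(\Phi_0\cdot\bt)\bt$. So \eqref{cross} gives
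\begin{equation}\label{flux}
\bR_j=\Phi_j-\bt+O(\theta^2).
\end{equation}

\emph{Step 3: linearization.} Extend $\la$ and $\beta$ to $2J_k$-periodic sequences with $\la_{-j}=\la_j$ and $\beta_{-1-j}=\beta_j$. For $0\le j<J_k$ put $s_{-1-j}=-s_j$ and $s_{J_k+j}=-s_{J_k-1-j}-2\theta\bn$. Then
\[
\xi_{j+1}-\xi_j=L\big((1+\beta_j)\bt+s_j+O(\theta^2)\big)\qquad(-J_k\le j<2J_k).
\]
For $i<l$, let $\bar\beta_{il}=\bar\beta_{li}$ be the mean of $\beta_i,\dots,\beta_{l-1}$. We expand each term in Lemma \ref{lem:dil} and in $\Phi_j$. By \eqref{cross} and \eqref{flux},
\begin{gather}
\frac{D_j}{TL}=\mathcal A_1(\la,\beta)_j+O(\theta^2),\qquad\bR_j\cdot\bt=\mathcal A_2(\la,\beta)_j+O(\theta^2),\label{long}\\
\bR_j^\perp=\Phi_j^\perp+O(\theta^2)=\sum_{|b|<J_k}w_bs_{j+b}+O(\theta^2),\label{trans}
\end{gather}
where
\begin{align*}
\mathcal A_1(\la,\beta)_j&=\frac1{2S}\sum_{l\ne j}|l-j|^{-a}(\la_j+\la_l-a\bar\beta_{jl}),\\
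\mathcal A_2(\la,\beta)_j&=\frac1S\sum_{i\le j<l}(l-i)^{-a-1}\big(\la_i+\la_l-(a+1)\bar\beta_{il}\big),\\
w_b&=\frac1S\sum_{t>|b|}(t-|b|)t^{-a-2}.
\end{align*}

The operator $\mathcal A=(\mathcal A_1,\mathcal A_2)$ is a convolution on $\mathbb Z$ with a summable $2\times2$ kernel. For finitely supported sequences,
\begin{multline*}
2S\sum_j\la_j\mathcal A_1(\la,\beta)_j-aS\sum_j\beta_j\mathcal A_2(\la,\beta)_j\\
=\sum_{i<l}(l-i)^{-a}\big[(\la_i+\la_l-a\bar\beta_{il})^2+a\bar\beta_{il}^2\big].
\end{multline*}
The terms with $l-i\le2$ control the $\ell^2$ norms of $\beta_j$, $\la_j+\la_{j+1}$ and $\la_j+\la_{j+2}$, and hence that of $\la_j$. So the symbol of $\mathcal A$ is invertible at every frequency. By Wiener's lemma, $\mathcal A$ is invertible on $\ell^\infty$, with a bound depending only on $a$. It commutes with translations and reflections. So it is also invertible, with the same bound, on the pairs $(\la,\beta)$ with the symmetries above.

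Next, $w_b=w_{-b}\ge0$ and $\sum_bw_b=1$, while $1-w_0\le\sum_t(t^{-3}-t^{-4})<\frac18$. We have $|s_j|\le\de$ for $j<J_k$, and $|s_j|\le\de+2\theta$ for $j\ge J_k$. Since $\theta=4\de$, \eqref{trans} gives, for $0\le j<J_k$,
\begin{equation}\label{sbound}
|s_j-\bR_j^\perp|\le\tfrac18(2\de+\theta)+O(\theta^2)\le\de,\qquad|\Phi_j^\perp|\le\tfrac38\theta+O(\theta^2).
\end{equation}

\emph{Step 4: the corner.} Let $k<N$. By symmetry, $\Phi_{J_k}-\Phi_{J_k-1}$ is $-2$ times the projection of $\Phi_{J_k-1}$ onto $P_{k+1}$. By \eqref{sbound} it equals $-2\theta(\bn_{k+1}+\mathbf w)$, with $|\mathbf w|\le\frac38+O(\theta)$.

Put $\mathbf d=d_*\omega_k/|\omega_k|^{1+1/a}$, which is orthogonal to $\bt_{k+1}$. Seen from the corner in units of $L$, the centers $\xi_{k+1,l}$ with $|l|\le J_{k+1}$ lie at $\mathbf d+l\Theta^{-1}(\bt_{k+1}+O(\theta))$. Their masses are $\bar m_k\Theta^{-a/2}(1+O(\theta))$. We compare the sum with an integral, using $\Theta d_*\ge1/\theta$. The force that they exert on the corner, divided by $T$, is
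\[
\frac{I\,\Theta^{1-a/2}}S\Big(\frac{\mathbf d}{|\mathbf d|^{a+1}}+O(\theta d_*^{-a})\Big)=2\theta(\omega_k+O(\theta)).
\]
All other centers contribute $O(\theta^2)$. Hence
\begin{equation}\label{corner}
\Big|\omega_k-\frac{\bF_{J_k}}{2\theta T}-\bn_{k+1}\Big|\le\frac38+O(\theta)\le\frac12 .
\end{equation}

\emph{Step 5.} Consider the continuous map given on each polygon by
\begin{gather*}
(\la,\beta)\mapsto(\la,\beta)-\mathcal A^{-1}\Big(\frac D{TL},\bR\cdot\bt\Big),\\
s_j\mapsto s_j-\bR_j^\perp,\qquad\omega_k\mapsto\omega_k-\frac{\bF_{J_k}}{2\theta T}\quad(k<N).
\end{gather*}
Here $D$ and $\bR\cdot\bt$ are extended in the same way as $\la$ and $\beta$. By \eqref{long}, the first component is $O(\theta^2)$, hence at most $\de$. Together with \eqref{sbound} and \eqref{corner}, this shows that the set of configurations is mapped into itself. Brouwer's theorem gives a fixed point, and \eqref{detect} finishes the proof.
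\end{proof}

\subsection{The height bound and the limit}

So far the heights of the polygons could spread without bound as $N\to\infty$, and the wall would then disappear in the limit. A balance of torques excludes this.

\begin{lemma}\label{lem:height}
For the configuration of Lemma \ref{lem:solve}, $|\xi_i\cdot e_n|\le C$ for all $i$.
\end{lemma}

\begin{proof}
Fix $k\le N$ and keep the notation of the last proof. Let $\tau$ be the maximum of $|(\xi_j-\xi_0)\cdot e_n|$ over $0\le j<J_k$. We claim that
\begin{equation}\label{tau}
\tau\le C(L_k+r_k/T_k).
\end{equation}
The last step of $\Ga_k$ and the passage to $\Ga_{k+1}$ change the height by $O(L_k)$. So the lemma follows from \eqref{tau} and \eqref{sums}.

We may assume that the maximum is attained at some $j_*\ge1$. Put $y=(\xi_{j_*}-\xi_0)\cdot e_n$ and $b=(\xi_{j_*}-\xi_0)\cdot\bt$. Let $Y_i=be_n$ on $\bigcup_{l<k}\Ga_l$ and at the midpoints of $\Ga_k$. For $1\le j\le j_*$ let
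\[
Y_j(x)=be_n-\big((x-\xi_0)\cdot\bt\big)e_n+\big((x-\xi_0)\cdot e_n\big)\bt ,
\]
and transport these fields by $\mathfrak G$. Let $Y_i=0$ at all other centers. Let $\Sigma$ consist of the midpoints, the corners and the images of $\xi_{j_*}$. Then (a) of Lemma \ref{lem:work} holds.

The horizontal part of $Y_i(\xi_i)$ has length at most $\tau$, and it vanishes except at non-corner centers of $\Ga_k$. The vertical part $\varphi_i$ changes by $O(L_k)$ at each step along $\Ga_k$. It equals $b$ at the midpoints and on the inner polygons, and $0$ at the corners and on the outer polygons. By Lemma \ref{lem:geo}, $|\varphi_i-\varphi_j|\le Cd_{ij}$. So (b) holds too.

Since $h_i=0$ whenever $Y_i\ne0$, \eqref{work} gives
\begin{equation}\label{zero}
\Big|\sum_{\{i,l\}}\bff_{il}\cdot\big(Y_i(\xi_i)-Y_l(\xi_l)\big)\Big|\le o(1)T(\tau+L)+Cr_k .
\end{equation}
Each term equals $\bff_{il}\cdot(Y_i-Y_l)(\xi_i)$, because $Y_l$ is a Killing field. In particular it vanishes if $Y_i=Y_l$. By \eqref{pairs} and \eqref{cross}, pairs on different polygons contribute at most $\theta^2T\tau+C(TL+1)$. Pairs on $\Ga_k$ more than $J_k$ steps apart contribute at most $Cr_k$.

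For the remaining pairs write $Y_i-Y_l=\sum_{i\le j<l}(Y_j-Y_{j+1})$. Up to symmetry, only the steps $j=0$ and $j=j_*$ contribute. The field $Y_0-Y_1$ vanishes at $\xi_0$, and $Y_{j_*}-Y_{j_*+1}$ equals $y\bt$ at $\xi_{j_*}$. Both have bounded gradient, and $\sum_{i\le j<l,\,l-i\le J_k}|\bff_{il}|(l-i)L\le CTL$. So these pairs contribute
\[
2MTy\,\Phi_{j_*}\cdot\bt+O_\Theta(TL)=2MTy(1+O(\theta))+O_\Theta(TL).
\]
Since $|y|=\tau$, \eqref{zero} gives \eqref{tau}.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:main}]
Fix $M$ and $\Theta$ as above, any sufficiently small $\ka>0$, and $J\ge J(\ka)$. For each $N$ take the configuration of Lemma \ref{lem:solve}, and translate it vertically so that $\Pi=\R^n_+$. Denote the resulting functions by $f_N$ and $v_N=\mathcal Gf_N$. By Lemma \ref{lem:height}, all centers have height in $[1,C]$. By Lemma \ref{lem:geo}, $\Ga_k$ leaves every compact set as $k\to\infty$, uniformly in $N$. Hence $f_N=(v_N)_+^p$ on any given compact set when $N$ is large.

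We have $|f_N|\le C\sum_im_i\mu_i^{-n}\jp{z_i}^{-n-\sigma}$, and the total mass of $\Ga_k$ decays geometrically in $k$. So the $f_N$ are locally uniformly bounded and bounded in $L^1$, and $\int_{|x|>R}|f_N|\to0$ as $R\to\infty$, uniformly in $N$. Their potentials $v_N$ are therefore locally bounded and equicontinuous.

Along a subsequence, all centers and scales converge, and $v_N\to v$ locally uniformly. The limit satisfies $v=\mathcal G(v_+^p)$ and $v_+^p\in L^1$. By Lemma \ref{lem:red}, $v(\xi_i)\ge\frac A2\mu_i^{-\al}$ at every limiting center. Hence $v>0$ in $\R^n_+$, and $v$ is unbounded on the strip that contains the centers.
\end{proof}

\section{An extension}\label{sec:ext}

The case $\ga=2$ of Proposition \ref{prop:main} shows that the exponent of Gidas and Spruck \cite{GS} for the Lane--Emden problem is also optimal, in dimensions $n\ge5$.

\begin{theorem}\label{thm:LE}
Let $n\ge5$. There is $p_*>\frac{n+2}{n-2}$ such that \eqref{LE} has a solution $v\in C^2(\R^n_+)\cap C(\overline{\R^n_+})$ for every $p\in(\frac{n+2}{n-2},p_*)$.
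\end{theorem}

\begin{proof}
For $\ga=2$ the kernel $G$ is a multiple of the Dirichlet Green function of $\R^n_+$, and $a=n-2\ge3$. By elliptic regularity, a multiple of the solution in Proposition \ref{prop:main} is a classical solution of \eqref{LE}.
\end{proof}

These solutions are unbounded on a strip, as they must be by \cite{DSS}. Theorem \ref{thm:LE} shows that the additional hypotheses in \cite{CLZ,DFP,DSS} cannot simply be dropped. Combined with \cite{DSS}, it also shows that positive solutions of \eqref{LE} need not be monotone in $x_n$, a question recorded as open in \cite{LS}.

\end{document}
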